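\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\newtheorem{questionintro}{Question}
\newtheorem{corollaryintro}{Corollary}
\newtheorem{definintro}{Definition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\cat}[1]{\mathsf{#1}}
\newcommand{\Db}{\cat{D}^{\mathrm b}}
\newcommand{\GK}{\cat{GK}}
\newcommand{\ko}{\mathscr O}
\newcommand{\kq}{\mathscr Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\Hom}{Hom}
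\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Semiorthogonal components and birational classes]{Semiorthogonal components and birational classes of geometrically rational surfaces over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a minimal geometrically rational surface over an arbitrary field. We show that a geometrically rational surface $X$ is birational to $S$ if and only if some semiorthogonal decomposition of $\Db(X)$ consists of the Griffiths--Kuznetsov component of $S$ and of zero-dimensional components. The decomposition need not be related to the geometry of $X$. If $\deg(S)\leq 4$, it suffices that the main component of $\Db(S)$ embed in $\Db(X)$. This extends the rationality criterion of Auel and Bernardara to every birational class of geometrically rational surfaces.
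\end{abstract}

\maketitle

\section*{Introduction}

By Orlov's formula, blowing up a closed point of a surface adds to the derived category a component $\Db(l)$, where $l$ is the residue field of the point. One would therefore like to read off the birational class of a surface from a semiorthogonal decomposition, by discarding such zero-dimensional components. The difficulty is that decompositions are far from unique. Even a rational surface can have a phantom component \cite{Krah}, so a statement about one preferred decomposition does not carry over to the others.

Auel and Bernardara \cite[Thm.~1]{AB} proved a criterion that does apply to all decompositions. Let $S$ be a del Pezzo surface over a field $k$, of Picard rank one or of degree at least $5$. Then $S$ is $k$-rational if and only if it is \emph{categorically representable in dimension $0$}, that is, $\Db(S)$ has some semiorthogonal decomposition into categories $\Db(l)$ with $l/k$ finite and separable. This recognizes one birational class among a restricted set of surfaces.

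\begin{questionintro}\label{q}
Can every birational class of geometrically rational surfaces be recognized from the components of an arbitrary semiorthogonal decomposition?
\end{questionintro}

We first recall the components to be looked for, following \cite{AB,BD}. A minimal geometrically rational surface $S$ has a Mori fibration $\pi\colon S\to B$ onto a point or a conic. We put $\cat K_S=\ker R\pi_*\subset\Db(S)$. When $B$ is a point, this is $\langle\ko_S\rangle^\perp$.

\begin{definintro}
The \emph{Griffiths--Kuznetsov component} $\GK_S$ is the following unordered list of categories. If $\deg(S)\leq4$, it consists of $\cat K_S$, together with $\Db(k,[B])$ when $B$ is a nonsplit conic. If $\deg(S)\geq5$, it consists of the components $\Db(l,\alpha)$ with $\alpha\neq0$ in the standard decomposition of $\Db(S)$, see Table~\ref{table}.
\end{definintro}

Our main theorem answers Question~\ref{q}.

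\begin{theoremintro}\label{thm:main}
Let $S$ and $X$ be smooth projective geometrically rational surfaces over an arbitrary field $k$, with $S$ minimal. The following are equivalent:
\begin{enumerate}
\item $X$ is $k$-birational to $S$.
\item $\Db(X)$ has a semiorthogonal decomposition whose components are, in any order, the members of $\GK_S$ and categories representable in dimension $0$.
\end{enumerate}
\end{theoremintro}

In low degree a single component suffices, and nothing has to be known about its complement.

\begin{theoremintro}\label{thm:embed}
In the situation of Theorem~\ref{thm:main}, suppose that $\deg(S)\leq4$. Then $X$ is $k$-birational to $S$ if and only if there is a fully faithful Fourier--Mukai functor $\cat K_S\to\Db(X)$.
\end{theoremintro}

Some bound on the degree is needed here. For $S=C\times\PP^1\to C$, the category $\cat K_S\simeq\Db(C)$ embeds in the derived category of every conic bundle over $C$.

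Taking $S=\PP^2$, taking the standard decomposition of a minimal $X$, and taking for $S$ a minimal model of $X'$, we obtain three special cases of Theorem~\ref{thm:main}.

\begin{corollaryintro}\label{cor:main}
Let $X$ and $X'$ be geometrically rational surfaces over an arbitrary field.
\begin{enumerate}
\item $X$ is rational if and only if it is categorically representable in dimension $0$.
\item If $X$ and $X'$ are minimal, they are birational if and only if $\GK_X=\GK_{X'}$.
\item If $\Db(X)\simeq\Db(X')$, then $X$ and $X'$ are birational. In particular, one has a rational point if and only if the other does.
\end{enumerate}
\end{corollaryintro}

Over perfect fields, the implication (1)$\Rightarrow$(2) of Theorem~\ref{thm:main} is due to Auel--Bernardara and Bernardara--Durighetto \cite{AB,BD}, so our contribution is the converse. Vial \cite[Thm.~3.7]{Vial} deduced the rationality of a geometrically rational surface over a perfect field from a $k$-exceptional collection of maximal length. The closest recent work is that of Elagin, Schneider and Shinder \cite{ESS}. Over a perfect field, they use the minimal model program to construct a canonical mutation class of decompositions, whose components they call atoms. They show that atoms detect rationality and classify birationally the surfaces with a minimal model of degree at least $5$, and they conjecture Corollary~\ref{cor:main}(2), see \cite[Conj.~5.29]{ESS}. Elagin \cite{Elagin} proved this for quartic del Pezzo surfaces over perfect fields of characteristic not $2$. These results on atoms compare two standard decompositions. In Theorems~\ref{thm:main} and~\ref{thm:embed}, the surface $X$ may be blown up any number of times, and the position of the components in $\Db(X)$ is unknown.

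For this reason we cannot rely on a classification of exceptional collections, as is done in \cite{AB}. We follow a family of objects instead. The category $\cat K_S$ contains a versal family, of dimension one or two, whose base (with its Brauer class) remembers the birational class of $S$. We transport this family to $X$ and filter it. At each step one of the two factors carries the whole family, because otherwise the base would be too close to a quiver moduli space to come from a surface of degree at most $4$. We end with the points of $X$ or the fibres of a conic fibration. The tools are Mukai's lemma \cite{Mukai}, the reduction of bimodule problems \cite{CB}, Fourier--Mukai transforms of genus one fibrations \cite{Br2}, and the restriction argument for prioritary sheaves \cite{Walter}. The strategy is akin to Schofield's treatment of moduli spaces on $\PP^2$ \cite{Schofield}.

Two questions are left aside. First, we assume that $X$ is geometrically rational. A surface satisfying condition (2) of Theorem~\ref{thm:main} has a full exceptional collection over $\bar k$, so Orlov's rationality conjecture for surfaces (see \cite{LZ} for collections of line bundles) would make this assumption redundant there. Second, on the side of $S$ we use the standard list $\GK_S$; we do not compare two nonstandard decompositions with each other.

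{\small
\subsection*{Structure}
Part 1 contains the background. Section~\ref{sec:surfaces} treats standard decompositions and a root lattice attached to admissible subcategories, and Section~\ref{sec:bimodules} treats bimodule problems. Part 2 contains the proofs of the main results. Sections~\ref{sec:modular}--\ref{sec:low} deal with degree at most $4$, and Section~\ref{sec:high} with degree at least $5$.

\subsection*{Notations}
A \emph{surface} is smooth, projective and geometrically rational. We write $\ol X=X_{\bar k}$, $\deg(X)=K_X^2$, and $\rho(X)$ for the Picard rank. The absolute Galois group $G_k$ acts on $\Pic(\ol X)$ and $K_0(\ol X)$ through a finite quotient, since $X$ is separably split \cite{Coombes}. Functors and equivalences are $k$-linear and of Fourier--Mukai type. In particular, they have adjoints and extend to any field extension. We write $\hom$ and $\ext^i$ for the dimensions of $\Hom$ and $\Ext^i$, and call $P$ \emph{rigid} if $\Ext^1(P,P)=0$.
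}

\part{Background on surfaces and bimodules}

\section{Geometrically rational surfaces}\label{sec:surfaces}

\subsection{Standard decompositions}

We use the following facts from \cite{Isk}. A minimal surface is a del Pezzo surface with $\rho=1$ or a conic bundle $S\to C$ with $\rho=2$. A conic bundle with $\rho=2$ and degree $8-n<8$ has $n$ singular geometric fibres. It is minimal exactly when its degree is $4$ or at most $2$. If $F$ is the class of a geometric fibre, then $\Pic(\ol S)^{G_k}=\ZZ K_S\oplus\ZZ F$. For $k$ perfect, the class of the generic fibre in $\Br(k(C))$ has nonzero residue at each point with singular fibre.

Let $S$ be minimal of degree at least $5$. By \cite[\S\S6--10, App.~C]{AB}, there is a semiorthogonal decomposition of $\Db(S)$ into categories $\Db(l,\alpha)$, with $l/k$ a separable field extension and $\alpha\in\Br(l)$. The pairs $(l,\alpha)$ with $\alpha\neq0$ are the nontrivial factors of the two pairs $(L,\kappa)$ and $(M,\lambda)$ in Table~\ref{table}. Here $L$ is an \'etale cubic algebra and $2\kappa=0$, while $M$ is an \'etale quadratic algebra and $3\lambda=0$. Both classes have trivial corestriction to $k$. Over any extension of $k$, the surface has a point if and only if it is rational, if and only if $\kappa$ and $\lambda$ split.

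\begin{table}[ht]
\centering\small
\begin{tabular}{||l||c|c||}
\hline
$S$ & $(L,\kappa)$ & $(M,\lambda)$\\ \hline\hline
Severi--Brauer surface $\SB(\alpha)$ & $\kappa=0$ & $(k^2,(\alpha,-\alpha))$\\ \hline
$R_{l/k}\SB(\gamma)$, with $l$ a quadratic field & $(l\times k,(\gamma,\cor\gamma))$ & $\lambda=0$\\ \hline
conic bundle of degree $8$, birational to $\SB(a)\times\SB(b)$ & $(k^3,(a,b,a+b))$ & $\lambda=0$\\ \hline
del Pezzo surface of degree $6$ & $L$ a field & $M$ a field\\ \hline
del Pezzo surface of degree $5$ & $\kappa=0$ & $\lambda=0$\\ \hline
\end{tabular}
\medskip
\caption{Minimal surfaces of degree at least $5$. A conic bundle of degree $8$ is a product of conics or has a section; in the latter case $b=0$.}\label{table}
\end{table}

\subsection{The root lattice}

For an admissible subcategory $\cat A\subset\Db(X)$, let $R(\cat A)\subset K_0(\cat A_{\bar k})$ be the group of classes whose Galois conjugates sum to zero. Put $R(X)=R(\Db(X))$.

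\begin{lemma}\label{lem:root}
The Euler form makes $R(\cat A)$ an even positive definite lattice, and a semiorthogonal decomposition of $\Db(X)$ gives an orthogonal decomposition of $R(X)$. Moreover:
\begin{enumerate}
\item $R(\Db(l,\alpha))=A_{[l:k]-1}$;
\item $R(\cat K_S)=D_5,E_6,E_7,E_8$ for a del Pezzo surface with $\rho=1$ and degree $4,3,2,1$;
\item $R(\cat K_S)=D_n$ for a conic bundle with $\rho=2$ and degree $8-n\leq4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $(\mathrm{rk},c_1,\chi)\colon K_0(\ol X)\to\ZZ\oplus\Pic(\ol X)\oplus\ZZ$ is an equivariant isomorphism. It identifies $R(X)$ with the orthogonal of $\Pic(\ol X)^{G_k}$, and the Euler form with minus the intersection form. The invariant classes include $K_X$ and an ample class, so this lattice is even and positive definite. A semiorthogonal decomposition splits $K_0(\ol X)$ equivariantly, and the summands of $R(X)$ are orthogonal because $\chi$ is symmetric on $R(X)$.

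Over $\bar k$, the category $\Db(l,\alpha)$ is generated by $[l:k]$ orthogonal exceptional objects, permuted transitively. This gives (1). In (2) and (3) we have $R(\cat K_S)=R(S)$, which is $K_S^\perp$ and $\langle K_S,F\rangle^\perp$ respectively.
\end{proof}

By the blow-up formula, the root system of $R(X)$ has at most one component not of type $A$. We call it the \emph{type} of $X$, and say that $X$ has type $A$ if there is none. The type is a birational invariant, as one sees by factoring a birational map over the perfect closure. It is $A$ exactly when the minimal models of $X$ have degree at least $5$. A surface birational to a conic bundle is never of type $E$. Since the root system of an orthogonal sum of even lattices is the disjoint union of their root systems, we also get the following.

\begin{corollary}\label{cor:type}
If $S$ is as in Lemma~\ref{lem:root}(2) or (3) and $\cat K_S$ embeds in $\Db(X)$, then $X$ and $S$ have the same type.
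\end{corollary}

\subsection{Birational invariance in low degree}

The next result goes back to Segre, Manin and Iskovskikh for $d\leq3$, and is due to Shramov--Trepalin for $d=4$; see also \cite{ESS,Elagin}.

\begin{theorem}[{\cite[Thms.~1.2 and 1.8]{ST}}]\label{thm:ST}
Over any field, birational del Pezzo surfaces of Picard rank one and of the same degree $d\leq4$ are isomorphic.
\end{theorem}

\begin{proposition}\label{prop:easy}
If $S$ and $S'$ are birational minimal surfaces and $\deg(S)\leq4$, then $\GK_S=\GK_{S'}$.
\end{proposition}

\begin{proof}
If $\rho(S)=1$, the type shows that $S'$ is a del Pezzo surface of rank one and of the same degree, and Theorem~\ref{thm:ST} applies. For conic bundles the statement is proved in \cite{BD} when $k$ is perfect. Over any field, a birational map is a composition of Sarkisov links between regular Mori fibre spaces \cite{BFSZ}. A link starting at the minimal conic bundle $S\to C$ has type II or IV. We check that it ends at a smooth conic bundle of the same degree, with the same list.

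A link of type II blows up a closed point $x$ of some multiplicity $\mu$ on a fibre $F_c$, by $\sigma\colon Z\to S$, and contracts the strict transform $\widetilde F$, by $\tau\colon Z\to S'$. The equality $\widetilde F^2=K_Z\cdot\widetilde F$ reads $\mu(\mu+1)[k(x):k(c)]=2$. So $x$ is a smooth rational point of the integral conic $F_c$, and both $S$ and $S'$ are smooth over a neighbourhood of $c$. The functor $R\tau_*(L\sigma^*(-)\otimes\ko(-\widetilde F))$ is an equivalence $\cat K_S\to\cat K_{S'}$. Indeed, this is \'etale local on $C$, and near $c$ the functor matches the two relative bundles $\ko(-1)$.

In a link of type IV, $S$ is a del Pezzo surface with two conic fibrations. In degrees $2$ and $1$, the Geiser or Bertini involution exchanges them. In degree $4$ the fibre classes satisfy $F+F'=-K_S$, so the two bases have the same Brauer class. Mutation turns $\langle\cat K_S,\ko(-F),\ko\rangle$ into $\langle\cat K',\ko,\ko(F')\rangle$, where $\cat K'\simeq\cat K_S$ is the kernel for the second fibration.
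\end{proof}

\section{Bimodule problems}\label{sec:bimodules}

Let $\Lambda$ be a finite dimensional $k$-algebra and $V$ a finite dimensional $\Lambda$-bimodule. The connected algebraic group $\Lambda^\times$ acts on the affine space $V$ by conjugation.

\begin{proposition}\label{prop:bimodule}
Suppose that $k$ is infinite and perfect, and let $N=k(V)^{\Lambda^\times}$.
\begin{enumerate}
\item $N$ is not the function field of a surface of type $E$.
\item If $N$ is the function field of a smooth projective curve, then every class in the kernel of $\Br(N)\to\Br(k(V))$ is ramified at no more than three geometric points.
\end{enumerate}
\end{proposition}

\begin{proof}
We assume that $N$ has transcendence degree $1$ or $2$.

\emph{Step 1: reduction to a simple bimodule.} As in \cite{CB}, we allow more generally the actions $g\cdot v=gvg^{-1}-d(g)g^{-1}$, where $d\colon\Lambda\to V$ is a derivation. A change of origin in $V$ changes $d$ by an inner derivation. We argue by induction on $\dim V$. Let $V_1\subset V$ be a maximal sub-bimodule, let $V_2=V/V_1$, and let $d_2\colon\Lambda\to V_2$ be the induced derivation.

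Suppose that $\Lambda^\times$ has a dense orbit on $V_2$. We may assume that it is the orbit of $0$. The stabilizer is the unit group of the subalgebra $\Lambda_1=\ker d_2$, and the preimage of the orbit in $V$ is $\Lambda^\times\times^{\Lambda_1^\times}V_1$. Hence $N=k(V_1)^{\Lambda_1^\times}$. A Brauer class split by $k(V)$ is split by $k(\Lambda^\times\times V_1)$, and so by $k(V_1)$. The induction hypothesis applies to $(\Lambda_1,V_1,d)$.

Suppose that there is no dense orbit on $V_2$. The radical $J$ of $\Lambda$ annihilates $V_2$ on both sides, so $d_2|_J$ is a map of bimodules. It is zero, since otherwise $1+J$ would act transitively on $V_2$. Thus $d_2$ factors through the separable algebra $\Lambda/J$ and is inner, and we may assume that $d_2=0$. The field $N_2=k(V_2)^{\Lambda^\times}$ is transcendental over $k$ and algebraically closed in $k(V)$.

If $N_2\neq N$, the transcendence degrees are $1$ and $2$. The invariant field $N$ is linearly disjoint from $k(V_2)$ over $N_2$, and by L\"uroth's theorem their compositum is rational over $k(V_2)$. As $k(V_2)/N_2$ is separable, $N$ is the function field of a conic over $N_2$, which proves (1) in this case. If $N_2=N$, we can replace $V$ by $V_2$, since $k(V)/k(V_2)$ is purely transcendental. So we may assume that $\Lambda$ is semisimple, $V$ is simple, and $d=0$.

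\emph{Step 2: quivers.} Discard the factors of $\Lambda$ that act by zero. Over $\bar k$, the space $V$ is then a representation space of a quiver. Its connected components are Galois conjugate. Let $q$ be the value of the Tits form on the dimension vector of one component.

If $\Lambda$ is simple, a component has $s$ vertices of the same dimension $a$, each with $u\geq1$ incoming and $u$ outgoing arrows. Then $q=sa^2(1-u)$.

Otherwise $\Lambda$ has two simple factors. A component has $s$ sources of dimension $a$ and valence $u$, and $t$ sinks of dimension $b$ and valence $w$, with $su=tw$. Since there is no dense orbit, $b<wa$ and $a<ub$. If $2b>wa$, we reflect at all the sinks, replacing the general surjection $\bar k^{wa}\to\bar k^b$ by its kernel. This operation is defined over $k$. By Hilbert's Theorem 90, the old and the new space are both rational over the same form of a product of Grassmannians. Hence neither $N$ nor the kernel in (2) changes, while $a+b$ decreases. Arguing in the same way at the sources, we may assume that $2b\leq wa$ and $2a\leq ub$. Then
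\begin{equation}\label{eq:tits}
-2q=sa(ub-2a)+tb(wa-2b)
\end{equation}
is a sum of two nonnegative terms.

In both cases the dimension vector lies in the fundamental region of \cite{Kac}. Each component contributes at least $1-q$ to the transcendence degree of $N$, so $q=0$ or $q=-1$.

Let $q=0$. Each component is an extended Dynkin quiver, with dimension vector a multiple $n\delta$ of the minimal imaginary root. The simple regular representations of dimension $\delta$ (the simple ones, for an oriented cycle) are parametrized by a curve $U$ which is the complement of at most three points in $\PP^1$. A general representation of dimension $n\delta$ is a sum of $n$ of them. In transcendence degree $2$, it follows that $N$ is the function field of a form of $\PP^1\times\PP^1$ or of $\mathrm{Sym}^2\PP^1=\PP^2$, which has type $A$. In transcendence degree $1$, the quiver is connected and $n=1$. An open subset of $V$ then maps smoothly onto a $k$-form of $U$, with geometrically integral fibres. Pullback along this map is injective on residues, so a class split by $k(V)$ is unramified on $U$. This proves (2).

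Let $q=-1$, so that the quiver is connected. If all vertices have dimension $1$, then $\Lambda^\times$ is a torus. Its image lies in a maximal $k$-torus of $\mathrm{GL}(V)$, which has an open orbit. So $N$ is the function field of a two-dimensional torus, and is rational \cite{Vos}. This covers the case where $\Lambda$ is simple, and the case where both terms of \eqref{eq:tits} equal $1$. In the remaining case we may assume that $wa=2b$. Then $sa$ divides $2$, and $q=sa^2-tb^2$ gives $tb^2=sa^2+1\in\{2,3,5\}$. Thus $b=1$, and either $a=1$ or $(s,a,t)=(1,2,5)$. The last quiver describes five points on a line, so $N$ is the function field of a del Pezzo surface of degree $5$, which has type $A$.
\end{proof}

\part{Recognizing a birational class}

\section{Modular objects}\label{sec:modular}

Until the proof of Theorem~\ref{thm:embed}, we fix $S$, a variety $Y$, and a class $\beta\in\Br(k(Y))$ of one of the following two kinds.
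\begin{itemize}
\item[(E)] $k$ is perfect, $S$ is a del Pezzo surface with $\rho=1$ and degree at most $3$, $Y=S$, and $\beta=0$.
\item[(C)] $S\to C$ is a conic bundle with $\rho=2$ and degree at most $4$, $Y=C$, and $\beta$ is the class of the generic fibre.
\end{itemize}
Let $m=\dim Y$, and let $\eta$ be the generic point of $Y$. By Tsen's theorem, $\beta$ splits over $\bar k(Y)$. So a twisted object $P\in\Db(X_\eta,\beta)$ spreads out to a family $\{P_y\}$ of objects of $\Db(\ol X)$, over a dense open set $U\subset\ol Y$. Ranks, Chern classes, stability and dimensions of Ext groups of $P$ refer to the geometric generic member $P_{\bar\eta}$, or equivalently to a general $P_y$.

\begin{definition}
We call $P$ a \emph{modular object on $X$} if, for $U$ small enough, the $P_y$ are pairwise nonisomorphic and the Kodaira--Spencer maps $\theta\colon T_yU\to\Ext^1(P_y,P_y)$ are bijective.
\end{definition}

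A fully faithful Fourier--Mukai functor preserves and reflects this property.

\begin{example}\label{ex:start}
The category $\cat K_S$ contains a modular object. In case (E), take the ideal sheaves of the points of $S$. In case (C), take the $\beta$-twisted line bundle of degree $-1$ on the generic fibre, so that $P_y=\ko_{F_y}(-1)$.
\end{example}

By \emph{enlarging $k$} we mean replacing it by the perfect closure of $k(S)$. This affects neither modularity nor the image of the Galois group acting on Picard groups. The new field is infinite and perfect. It provides a point $y_0\in Y(k)$ with $\beta(y_0)=0$, lying in every dense open set chosen beforehand.

\subsection{Versal families}

\begin{lemma}\label{lem:versal}
Let $\{Q_u\}$ be a family of objects of $\Db(\ol X)$ over a smooth irreducible variety $U$. Suppose that the Kodaira--Spencer maps are surjective, of constant rank $e$.
\begin{enumerate}
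\item Let $\{R_t\}$ be a family over an irreducible variety, with $R_{t_0}\cong Q_u$, and let $U'$ be an open neighbourhood of $u$. Then a general $R_t$ is isomorphic to $Q_{u'}$ for some $u'\in U'$.
\item Each isomorphism class in $U$ is constructible of codimension $e$. Its tangent space at a general point is the kernel of the Kodaira--Spencer map.
\end{enumerate}
\end{lemma}

\begin{proof}
Isomorphism is a constructible condition. By the deformation theory of complexes \cite[\S3]{Lieblich}, the family is formally versal at each point. So, over the complete local ring at $t_0$, the family $\{R_t\}$ is pulled back from $U'$. Here the isomorphisms over the Artinian quotients algebraize by the theorem on formal functions. Passing to a generic point gives (1).

The hull of $Q_u$ is smooth of dimension $e$. Hence the family is trivial on a smooth formal subscheme of codimension $e$ through $u$, and the class of $u$ has codimension at most $e$ at $u$. Conversely, a family of mutually isomorphic objects over a variety is trivial on a dense open set, because the relative $\Hom$ is generically a vector bundle compatible with base change. So its Kodaira--Spencer map vanishes there. This gives (2).
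\end{proof}

In particular, the family is constant if $e=0$. Suppose that $e=1$, that $\dim U=2$, and that the family is defined over a perfect field $k$. Sending a point to the closure of its class in the Chow variety, and correcting by a power of Frobenius, we obtain a separable rational map onto a curve over $k$ whose general fibres are the isomorphism classes.

\begin{lemma}\label{lem:nolinear}
Let $k$ be infinite and perfect, and let $P$ be modular. Let $\{R_v\}$ be a family defined over $k$, parametrized by a $\Lambda$-bimodule $V$, whose isomorphism classes over $\bar k$ are the $\Lambda^\times$-orbits. Then there is no rational map $s\colon\ol Y\dashrightarrow\ol V$ with $P_y\cong R_{s(y)}$ as families.
\end{lemma}

\begin{proof}
Suppose that $s$ exists. By Lemma~\ref{lem:versal}(1), its image meets the general orbit. So $s$ induces a dominant map from $\ol Y$ to the rational quotient $V/\Lambda^\times$. This map is Galois equivariant and generically injective. It is generically unramified, since $R_v$ is constant along the orbits and $\theta$ is injective. Hence $k(Y)=k(V)^{\Lambda^\times}$. In case (E), this contradicts Proposition~\ref{prop:bimodule}(1).

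In case (C), we have over $k(V)$ an untwisted object $R$ and a $\beta$-twisted object $P$ which are geometrically isomorphic. Then $\Ext^1(R,P)$ is a $\beta$-twisted vector space of dimension $1$, so $k(V)$ splits $\beta$. As $\beta$ is ramified at four or more geometric points, this contradicts Proposition~\ref{prop:bimodule}(2).
\end{proof}

\subsection{D\'evissage}

We call a distinguished triangle $P'\to P\to P''$ \emph{good} if
\[
\Ext^i(P',P'')=0\ \text{ for } i\leq0,\qquad\text{and}\qquad\Ext^2(P'',P')=0 .
\]
By Serre duality, a short exact sequence of sheaves is good if $\Hom(P',P'')=\Hom(P',P''\otimes\omega_X)=0$.

\begin{lemma}[Mukai]\label{lem:mukai}
In a good triangle, every pair $(a',a'')\in\Ext^1(P',P')\oplus\Ext^1(P'',P'')$ is compatible with some $a\in\Ext^1(P,P)$, and $a$ determines the pair. In particular,
\[
\ext^1(P',P')+\ext^1(P'',P'')\leq\ext^1(P,P).
\]
\end{lemma}

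\begin{proof}
The square formed by $a'$, $a''$ and the connecting map commutes because $\Ext^2(P'',P')=0$. So it extends to a morphism of triangles. Since $\Hom(P',P'')=0$, the maps $\Ext^1(P',P')\to\Ext^1(P',P)$ and $\Ext^1(P'',P'')\to\Ext^1(P,P'')$ are injective.
\end{proof}

The next proposition is the main step.

\begin{proposition}\label{prop:devissage}
Let $P'\to P\to P''$ be a good triangle in $\Db(X_\eta,\beta)$, with $P$ modular. Then one of $P'$ and $P''$ is modular, and the other is rigid.
\end{proposition}

\begin{proof}
Shrink $U$ so that the triangle is good at every $y\in U$, and so that $e'=\ext^1(P'_y,P'_y)$ and $e''=\ext^1(P''_y,P''_y)$ are constant. Then enlarge $k$. Kodaira--Spencer classes commute with morphisms of families. So Lemma~\ref{lem:mukai} shows that
\[
(\theta',\theta'')\colon T_yU\longrightarrow\Ext^1(P'_y,P'_y)\oplus\Ext^1(P''_y,P''_y)
\]
is surjective.

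Fix $y$, and let $Z_y$ be the set of $z\in U$ with $P'_z\cong P'_y$ and $P''_z\cong P''_y$. Put
\[
V=\Ext^1(P''_y,P'_y),\qquad\Lambda=\End(P'_y)\times\End(P''_y),
\]
and let $R_v$ be the extension with class $v\in V$. The vanishing of $\Ext^{\leq0}(P'_y,P''_y)$ implies that any map $R_v\to R_w$ extends uniquely to a morphism of triangles. Hence the isomorphism classes in $V$ are the $\Lambda^\times$-orbits.

Let $U_y\subset U$ be the open set of $z$ with $\Ext^{\leq0}(P'_y,P''_z)=\Ext^{\leq0}(P'_z,P''_y)=0$. It contains $Z_y$. By the same uniqueness, if $z\in U_y$ and $P_z\cong R_v$, then $z\in Z_y$. Now let $U'\subset U_y$ be any open set meeting $Z_y$. By Lemma~\ref{lem:versal}(1), a general $R_v$ is isomorphic to $P_z$ with $z\in U'\cap Z_y$, and $z$ is determined by $v$. So any two nonempty open subsets of $Z_y$ meet. We conclude that \emph{$Z_y$ is irreducible, and a general $R_v$ is isomorphic to $P_z$ with $z\in Z_y$.}

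Suppose that $e'+e''=0$. Then $P'$ and $P''$ are constant. Take $y=y_0$, so that $\Lambda$, $V$ and $\{R_v\}$ are defined over $k$. After trivializing $P'$ and $P''$ on an open set, the extension class gives a map $s$ as in Lemma~\ref{lem:nolinear}. This is impossible.

Suppose that $m=2$ and $e'+e''=1$. The $Z_y$ are then the general fibres of a separable rational map $S\dashrightarrow Y'$ onto a curve. Let $Z$ be the generic fibre over a separable closure of $k(Y')$, and form $V$ and $\Lambda$ at a rational point of $Z\cap U$. The first paragraph of the proof of Lemma~\ref{lem:nolinear} shows that $Z$ is birational to $V/\Lambda^\times$ over this field, dominance being the assertion in italics. By L\"uroth's theorem, $Z$ is rational. So $S$ is birational to a conic bundle over $Y'$, although it has type $E$.

Therefore $e'+e''=m$. Then $(\theta',\theta'')$ is injective, so $Z_y$ is finite. Being irreducible, it is a point. If $e'=e''=1$, the isomorphism classes of $P'$ and of $P''$ define a map $S\dashrightarrow Y'\times Y''$ to a product of curves. It is generically injective and unramified, so $S$ is birational to a product of conics, which is again impossible. Thus one factor is rigid, hence constant, and the other is modular.
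\end{proof}

\begin{corollary}\label{cor:pure}
If $P$ is modular, then some subquotient of a cohomology sheaf of $P$ is a modular pure sheaf with irreducible support in $X_\eta$.
\end{corollary}

\begin{proof}
The truncation triangles of $P$ are good, because $\Ext^i$ between sheaves on a surface vanishes for $i>2$. So we may assume that $P$ is a sheaf. For a closed subset $Z\subset X_\eta$, let $P'\subset P$ be the largest subsheaf supported on $Z$. The sequence $0\to P'\to P\to P/P'\to0$ is good. Repeating, we reach a sheaf with a single associated point.
\end{proof}

\section{Torsion sheaves}\label{sec:torsion}

\subsection{Points and fixed curves}

A sheaf $Q$ of finite length has $\ext^1(Q,Q)=2\hom(Q,Q)$. So if a modular sheaf has dimension $0$, then $m=2$ and $P_y=\ko_{x(y)}$. The map $y\mapsto x(y)$ is generically injective and unramified, and therefore \emph{$S$ is birational to $X$}.

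\begin{lemma}\label{lem:fixed}
A modular object is never supported on $Z_\eta$, for a curve $Z\subset X$.
\end{lemma}

\begin{proof}
Suppose that $P$ is such an object. We may assume that $k$ is perfect, and we may pull $P$ back to any blow-up of $X$. We make the total transform of $Z$ a normal crossing divisor, blow up its nodes, and then blow up further smooth points of it. After this, every $k$-irreducible component is smooth, with negative normal bundle. A modular sheaf of dimension $0$ sweeps out $X$. So by Corollary~\ref{cor:pure}, we may assume that $P$ is a pure sheaf of dimension one on a thickening $D_n$ of one component $D$.

Suppose that the components of $\ol D$ have positive genus. The determinant of the $I_D$-adic graded sheaf of $P_y$ defines a rational map $\ol Y\dashrightarrow\Pic(\ol D)$. It is constant, since $\ol Y$ is rational. By Lemma~\ref{lem:versal}(1), this determinant must then be constant on $P_y\otimes\mathscr L$, for $\mathscr L$ general in $\Pic^0(\ol D_n)$. This is false, because $\Pic^0(\ol D_n)\to\Pic^0(\ol D)$ is surjective.

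So $\ol D$ is a disjoint union of lines. Let $\mathscr N$ be the normal bundle of $D$. The obstructions to identifying $D_n$, over $k$, with a thickening of the zero section of $\mathscr N$ lie in $H^1(T_D\otimes\mathscr N^{-j})$ and $H^1(\mathscr N^{-j})$ for $j\geq1$. These groups vanish. Thus pure sheaves supported on $D$ correspond to pairs $(W,\phi)$, with $W$ a vector bundle on $D$ and $\phi\in\Hom(W,W\otimes\mathscr N)$. Every such $\phi$ is nilpotent, as $\mathscr N$ is negative. By Grothendieck's theorem, the bundle $W$ underlying $P_y$ is generically constant. Enlarge $k$, and take for $W$ its value at $y_0$. Lemma~\ref{lem:nolinear}, with $\Lambda=\End(W)$ and $V=\Hom(W,W\otimes\mathscr N)$, gives a contradiction.
\end{proof}

\subsection{Moving curves}

Part (1) of the following lemma will be used in Section~\ref{sec:low}.

\begin{lemma}\label{lem:W}
Let $P$ be a modular sheaf on $X$, Gieseker stable for an ample class $H$.
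\begin{enumerate}
\item In case (C), if $P$ is torsion-free and $H\cdot K_X<0$, then $\chi(P,W)=-2$ for some $W\in\Db(X)$.
\item In case (E), if $P_y$ is supported on a moving fibre of a fibration $X\to B$ in curves of arithmetic genus one, then $\chi(P,W)=1$ for some $W\in\Db(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $\chi(P,P)=0$.

(1) Since $\beta$ has index $2$, there is an untwisted sheaf on $X_\eta$ which is geometrically $P^{\oplus2}$. By Langton's theorem \cite[\S2.B]{HL}, it extends to a flat family $\kq$ of semistable sheaves over $C$. Let $W$ be the derived pushforward of $\kq$ to $X$. Then $\chi(P_y,W)$ is the Euler characteristic of a complex $\mathscr R$ on $\ol C$, whose fibre at $t$ is $R\Hom(P_y,\kq_t)$. Take $y$ general. For $t\neq y$, the sheaf $P_y$ is not a Jordan--H\"older factor of $\kq_t$, so $\Hom$ vanishes. The group $\Ext^2$ vanishes because $H\cdot K_X<0$, and then $\Ext^1$ vanishes because $\chi=0$. Near $y$, the complex $\mathscr R$ is a sum of two copies of $\ko\to\ko$, in degrees $0$ and $1$. The differential vanishes to order one at $y$, since $\theta\neq0$. So $\chi(\mathscr R)=-2$.

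(2) As $P$ is simple, it is a sheaf on the fibre over an $\eta$-point of $B$. Resolve the resulting dominant map to a morphism $\widetilde Y\to B$. Its generic fibre is a regular projective curve over $k(B)$, and we apply Langton's theorem over this curve. We get a sheaf $\kq$ on $X\times_B\widetilde Y$ which extends $P$, and which is a flat family of semistable sheaves over a dense open subset of $B$. Define $W$ and $\mathscr R$ as before. For $y$ general, $\mathscr R$ is supported on the fibre of $\widetilde Y\to B$ through $y$. Since $P_y\otimes\omega_X\cong P_y$, the argument in (1) shows that it is supported at $y$. There it has the form $\ko\to\ko^2\to\ko$, in degrees $0,1,2$. The entries of the first map generate the maximal ideal, since $\theta$ is bijective. Hence $\mathscr R\cong\ko_y[-2]$.
\end{proof}

A \emph{model} of $X$ is a surface obtained from $X$ by a sequence of blow-ups and blow-downs between smooth surfaces over $k$.

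\begin{proposition}\label{prop:torsion}
Suppose that $X$ has the same type as $S$ and carries a modular torsion sheaf. Then either $X$ is birational to $S$, or we are in case (E) and some model of $X$ carries a torsion-free modular sheaf.
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:pure} and Lemma~\ref{lem:fixed}, we may assume that the sheaf $P$ is pure of dimension one, and that no component $D$ of the support of $P_{\bar\eta}$ is defined over $\bar k$. Each such $D$ has $\dim|D|\geq1$, and so is nef. By Riemann--Roch,
\begin{equation}\label{eq:torsion}
m=\hom(P,P)+\ext^2(P,P)+c_1(P)^2 .
\end{equation}

\emph{Step 1: reduction to $c_1(P)^2=0$.} Otherwise $m=2$, $P$ is simple, and $c_1(P)^2=1$. The support is connected with nef components, so $c_1(P)$ is a single integral curve $D$. We have $\dim|D|=h^0(\ko_D(D))\leq2$. In case of equality, $D\cong\PP^1$ and $X$ is birational to a Severi--Brauer surface, which its type forbids. So $|D|$ is a pencil with a single base point, necessarily $k$-rational. We blow up this point and pull back $P$. By Corollary~\ref{cor:pure} and Lemma~\ref{lem:fixed}, we may then replace $P$ by a pure sheaf on the strict transform of $D$, which has square $0$.

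\emph{Step 2: conics.} Now the components $D$ are geometric generic fibres of a fibration $f\colon X\to B$. It is defined over $k$, since it is given by a multiple of the invariant class $c_1(P)$. Suppose that $p_a(D)=0$. Then $X$ is not of type $E$, so we are in case (C). By \eqref{eq:torsion}, $P$ is simple. It is therefore a $\beta$-twisted line bundle on the fibre over an $\eta$-point of $B$. The resulting map $C\dashrightarrow B$ is generically injective and unramified, so it is an isomorphism. The function field of the generic fibre of $f$ splits $\beta\neq0$, so $\beta$ is the class of this conic. Hence $X$ and $S$ have isomorphic generic fibres.

\emph{Step 3: curves of genus one.} Suppose that $p_a(D)\geq1$. Near the support, $\omega_X$ has $p_a(D)$ sections that are independent on $D$. Multiplication by them gives $\ext^2(P,P)\geq\hom(P,P)$, and $\ext^2(P,P)\geq p_a(D)$ if $P$ is simple. So \eqref{eq:torsion} forces $m=2$, $P$ simple, and $p_a(D)=1$. We may assume that $f$ is relatively minimal, so that $\omega_X$ has degree zero on every component of every fibre.

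Every nonzero sheaf $Q$ supported on $D$ has $\ext^1(Q,Q)=2\hom(Q,Q)\geq2$. By Lemma~\ref{lem:mukai}, $P_{\bar\eta}$ has no proper nonzero subsheaf $Q$ with $\Hom(Q,P_{\bar\eta}/Q)=0$. So it is semistable and its Jordan--H\"older factors are isomorphic. Being simple, it is stable. This holds for every polarization.

Twist $P$ so that $\chi(P)\neq0$, let $v$ be its class, and take $W$ from Lemma~\ref{lem:W}(2). We claim that for a general ample $H\in\Pic(X)$, every semistable sheaf of class $v$ on $\ol X$ is stable. Let $Q$ be a proper nonzero subsheaf with the same reduced Hilbert polynomial. Then $\chi(Q)=c\,\chi(v)$ and $H\cdot(c_1(Q)-c\,c_1(v))=0$, with $0<c<1$. Only finitely many pairs $(c,c_1(Q))$ can occur, independently of $H$. So for $H$ general, $c_1(Q)-c\,c_1(v)$ is orthogonal to all of $\Pic(X)$. Riemann--Roch then gives $\chi(Q,W)=c\notin\ZZ$, which proves the claim.

Hence the stable sheaves of class $v$ have a projective moduli space over $k$ \cite{Langer}. It is fine, because $\chi(v,W)=1$ \cite[\S4.6]{HL}. For each of its points $Q$, the sheaf $Q\otimes\omega_X$ is stable with the same Hilbert polynomial, so $\ext^1(Q,Q)=1+\ext^2(Q,Q)\leq2$. The closure $\mathscr M$ of the image of $Y$ is therefore a smooth connected component, birational to $Y$, and $Q\otimes\omega_X\cong Q$ on $\mathscr M$.

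Let $\Phi\colon\Db(\mathscr M)\to\Db(X)$ be given by a universal sheaf $\mathscr U$. The sheaves at distinct points of $\mathscr M$ are orthogonal. At a single point, $\Phi$ is bijective on $\Hom$ and $\Ext^1$, hence on $\Ext^2$ by Serre duality. So $\Phi$ is fully faithful by \cite[Thm.~2.3]{Br1}, in any characteristic. Let $\mathscr L$ be sufficiently ample on $\mathscr M$. The objects $\Phi(I_y\otimes\mathscr L)$ form a modular family, and by Serre vanishing they are subsheaves of the sheaf $\Phi(\mathscr L)$. The only associated point of $\mathscr U$ lies over the generic point of $X$, so $\Phi(\mathscr L)$ is torsion-free.
\end{proof}

\section{Vector bundles and surfaces of low degree}\label{sec:low}

In \S\S\ref{subs:min}--\ref{subs:C}, we assume that $X$ has the same type as $S$, carries a modular object, and is \emph{not} birational to $S$. We look for a contradiction.

\subsection{Modular sheaves of least rank}\label{subs:min}

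By Corollary~\ref{cor:pure} and Proposition~\ref{prop:torsion}, some model of $X$ carries a torsion-free modular sheaf. Let $r$ be the least rank of such a sheaf on any model, and call those of rank $r$ \emph{minimal}.

\begin{lemma}\label{lem:min}
Let $P$ be a minimal sheaf on a model $X$, and let $H\in\Pic(X)$ be ample with $H\cdot K_X<0$.
\begin{enumerate}
\item $P$ is locally free and Gieseker semistable, $r\geq2$, and $\Ext^2(P,P)=0$.
\item $1-m\leq\chi(P,P)\leq0$. If $m=1$, then $P$ is stable.
\item If $E\subset\ol X$ is a smooth rational curve with $H\cdot(K_X+E)<0$, then the degrees of the summands of $P|_E$ differ by at most one.
\item Every model of $X$ carries a minimal sheaf.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Q=P^{\vee\vee}/P$. The triangle $Q[-1]\to P\to P^{\vee\vee}$ is good. The sheaf $Q$ is not modular, as $X$ is not birational to $S$. So it is rigid, hence zero. Line bundles are rigid, so $r\geq2$. Since $H\cdot K_X<0$, a step of the Harder--Narasimhan filtration gives a good sequence. By Proposition~\ref{prop:devissage} and minimality, $P$ is semistable. Then $\Hom(P,P\otimes\omega_X)=0$.

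(2) We have $\chi(P,P)=\hom(P,P)-m$. Let $Q_1,\dots,Q_p$ be the conjugates over $k(Y)$ of a Jordan--H\"older factor that is a subsheaf of $P_{\bar\eta}$. Let $P'$ be the largest subsheaf that is an iterated extension of the $Q_i$. It satisfies $\Hom(P',P_{\bar\eta}/P')=0$. It is thus an invariant \'etale point of the Quot scheme, and descends to $k(Y)$. The resulting sequence is good, so $P'=P$.

By conjugacy, all the $Q_i$ have the same multiplicity $a$, and $u=\sum_j\ext^1(Q_i,Q_j)$ is independent of $i$. As $P$ is not rigid, $u\geq1$. Hence $\chi(P,P)=pa^2(1-u)\leq0$. If $m=1$, it follows that $P$ is simple and $u=1$. If the $Q_i$ were rigid, they would be defined over $\bar k$, and their Ext-quiver would be a union of oriented cycles. They would then have finitely many iterated extensions of each length, and $P$ would be constant. So $\Ext^1(Q_i,Q_j)=0$ for $i\neq j$. Being simple, $P$ is equal to $Q_1$.

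(3) By semistability, $\Ext^2(P,P(-E))=\Hom(P,P(K_X+E))^*=0$. So the Kodaira--Spencer map of the family $P_y|_E$ is surjective. This family is generically constant, whence $H^1(\mathscr End(P|_E))=0$.

(4) For a blow-up, we pull back. Let $\sigma\colon X\to X_1$ contract a Galois orbit $E$ of $(-1)$-curves. Choose $H_1$ ample with $H_1\cdot K_{X_1}<0$, and apply (3) with $H=n\sigma^*H_1-E$ and $n\gg0$. After a twist by a multiple of $E$, the restriction of $P$ to each component is $\ko^{r-b}\oplus\ko(-1)^b$. Let $P''$ be the canonical quotient of $P|_E$ of type $\ko(-1)^b$, and let $P'=\ker(P\to P'')$. The bundle $P'|_E$ is an extension of $\ko^{r-b}$ by $\ko^b$, so it is trivial. Therefore the sequence is good, and $P'$ is pulled back from $X_1$. As $P''$ is rigid, $P'$ is modular.
\end{proof}

We will use Riemann--Roch in the form
\begin{equation}\label{eq:RR}
\chi(P,P)=2r\chi(P)-r^2+c_1(P)\cdot\bigl(rK_X-c_1(P)\bigr).
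\end{equation}

\subsection{Del Pezzo surfaces of degree at most 3}

\begin{proposition}\label{prop:E}
Case (E) is impossible.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:min}(4), we may assume that $X$ is minimal. By its type, it is a del Pezzo surface with $\rho=1$ and degree $d\leq3$. Let $P$ be a minimal sheaf, twisted so that $c_1(P)=tK_X$ with $0\leq t<r$. Semistability gives $H^2(P)=0$, and $H^0(P)=0$ if $t>0$. If $t=0$, then $\chi(P,P)\leq0$ and \eqref{eq:RR} give $\chi(P)\leq r/2$, so again $H^0(P)=0$ by Gieseker semistability. Thus $\chi(P)\leq0$, and
\[
-1\leq\chi(P,P)=2r\chi(P)-r^2+dt(r-t)\leq-r^2/4 .
\]
It follows that $r=2$, $t=1$, $d=3$, that $P$ is simple, and that $H^*(P)=0$.

Let $D$ be a smooth plane section of the cubic surface $\ol X$. Since $P^\vee(-D)\cong P$, we have $H^*(P^\vee)=H^*(P^\vee|_D)$. Moreover,
\[
h^0(\mathscr End(P|_D))=h^1(\mathscr End(P|_D))\leq\ext^1(P,P)+\ext^2(P,P\otimes\omega_X)=3 .
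\]
So $P^\vee|_D$, which has rank $2$ and degree $3$, is either stable or a sum of line bundles of degrees $1$ and $2$. In both cases it has $h^0=3$ and $h^1=0$, and it is generically generated by its sections. Hence $P\to H^0(P^\vee)^*\otimes\ko_X$ is injective, with cokernel $P_1$ of rank $1$. Up to shift, $P_1$ is the mutation of $P\in\langle\ko_X\rangle^\perp$ through $\ko_X$, so it is modular.

By Corollary~\ref{cor:pure}, $P_1$ has a modular pure subquotient. It is not torsion-free, because $r=2$. It does not have dimension $0$, because $X$ is not birational to $S$. In dimension $1$, its first Chern class would be a nonzero multiple of $K_X$, with square at least $3$, contradicting \eqref{eq:torsion}.
\end{proof}

\subsection{Conic bundles}\label{subs:C}

\begin{proposition}\label{prop:C}
In case (C), no model of $X$ is a conic bundle with $\rho=2$ and degree at most $4$.
\end{proposition}

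\begin{proof}
Let $\pi\colon X\to B$ be such a model, with fibre class $F$, and let $P$ be a minimal sheaf on it. Steps 1--3 apply to every such pair $(\pi,P)$. We use polarizations $H=H_0+nF$ with $n\gg0$.

\emph{Step 1: the restriction of $P$ to a general fibre is $\ko(j)^r$, with $j$ odd.} Since $P$ is semistable for all large $n$, it is semistable on a general fibre. If $j$ is even, we twist by a power of $\omega_X$ so that $j=0$. Then $P'=\pi^*\pi_*P$ is a subsheaf of $P$. The quotient $P''$ is supported on fibres, and $\pi_*P''=0$. In particular, $P''$ has no subsheaf of dimension $0$. As $\omega_X^{-1}$ is relatively generated, a general local section of it embeds $P''\otimes\omega_X$ in $P''$. So $\pi_*(P''\otimes\omega_X)=0$ as well, and the sequence is good. The sheaf $P'$ is not modular, since vector bundles on $\PP^1$ have no moduli. So $P''$ is modular, and Proposition~\ref{prop:torsion} gives a contradiction.

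\emph{Step 2: $X$ has degree $4$.} Twist $P$ so that $j=-1$. Then $c_1(P)=r(\frac12K_X+uF)$ for some rational number $u$. Restriction to the fibres shows that $H^0(P)=H^2(P)=0$. By Lemma~\ref{lem:min}(2) and \eqref{eq:RR},
\[
0=\chi(P,P)=2r\chi(P)-\tfrac14r^2(4-K_X^2).
\]
So $K_X^2=4$ and $\chi(P)=0$. Since $\pi_*P=0$ and $R^1\pi_*P$ is torsion, we get $R\pi_*P=0$. Thus $P$ restricts to $\ko(-1)^r$ on every smooth fibre.

\emph{Step 3: $u$ is an integer.} The class $F'=-K_X-F$ has $F'^2=0$ and $K_X\cdot F'=-2$, and it is effective by Riemann--Roch. If it is nef, it defines a second conic bundle structure. Step 1 then shows that $c_1(P)\cdot F'/r=2u-1$ is odd.

Otherwise, let $\Sigma$ be a Galois orbit of curves with $\Sigma\cdot F'<0$. It lies in the fixed part of $|F'|$ and is not vertical. So $\Sigma\cdot F=2$ and $\Sigma=-K_X-cF$ for an integer $c$. From $\Sigma\cdot F'=2-2c$ we get $c\geq2$. On the other hand, $\chi(\ko_\Sigma)=c$, and $\Sigma$ is reduced with at most two components. So $c=2$, and $\Sigma$ consists of two disjoint conjugate sections $\Sigma_1,\Sigma_2$ of square $-2$.

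By Lemma~\ref{lem:min}(3), $P|_{\Sigma_i}=\ko(e+1)^{r-b}\oplus\ko(e)^b$ with $0<b\leq r$. Let $P_1$ be the kernel of the surjection from $P$ onto the two quotients $\ko_{\Sigma_i}(e)^b$. The complex $R\Hom(P,\ko_{\Sigma_i}(e))$ has dimension $b$ and lies in degree $0$. Hence $P_1$ is the image of $P$ under the inverse spherical twists \cite{SeT} in the two orthogonal objects $\ko_{\Sigma_i}(e)$. So $P_1$ is a minimal sheaf. By Step 1, $c_1(P_1)\cdot F=-r-2b$ is an odd multiple of $r$. Thus $b=r$ and $u=e$.

In particular, $K_X\cdot c_1(P)/r=2-2u$ is an even integer. This statement is unaffected by twists by $\omega_X$.

\emph{Step 4: an elementary transformation.} For $D=aK_X+bF$, Riemann--Roch gives
\[
\chi(P(D))=r\bigl(uF\cdot D+\tfrac12D^2\bigr)=2r(a^2-ab-au).
\]
By Serre duality, $\chi(P,\mathscr L)$ is divisible by $2r\geq4$ for every line bundle $\mathscr L$ on $X$. For a closed point $x$, we have $\chi(P,\ko_x)=r\deg x$. These classes generate $K_0(X)$. So Lemma~\ref{lem:W}(1), which applies by Lemma~\ref{lem:min}(2), shows that $X$ has odd index.

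The index of a smooth variety can be computed from the separable closed points of any dense open subset \cite[Prop.~6.8, Thm.~9.2]{GLL}. So some smooth fibre $F_c$ contains a separable point of odd degree. Then $c$ is separable of odd degree, and the conic $F_c$ has a $k(c)$-point $x$. Let $\sigma\colon Z\to X$ be the blow-up of $x$, and let $\tau\colon Z\to X_1$ contract the strict transform $\widetilde F$ of $F_c$. The model $X_1$ is again a conic bundle with $\rho=2$ and degree $4$. By Step 2, $\sigma^*P\otimes\ko(-\widetilde F)$ is trivial along $\widetilde F$. It is therefore the pullback of a minimal sheaf $P_2$ on $X_1$. But
\[
K_{X_1}\cdot c_1(P_2)/r=K_X\cdot c_1(P)/r+\deg x
\]
is odd, which contradicts Step 3 for $P_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:embed}}

If $X$ is birational to $S$, then Proposition~\ref{prop:easy} and the blow-up formula give condition (2) of Theorem~\ref{thm:main}. In particular, $\cat K_S$ embeds in $\Db(X)$.

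Conversely, suppose that $\cat K_S$ embeds in $\Db(X)$, and let $X_0$ be a minimal model of $X$. By Corollary~\ref{cor:type}, $X_0$ has the same type as $S$, hence the same degree and Picard rank. If $S$ is a conic bundle, then $X$ carries a modular object by Example~\ref{ex:start}, and Proposition~\ref{prop:C} shows that $X$ is birational to $S$.

Let $S$ be a del Pezzo surface with $\rho=1$. If its degree is at most $3$, let $k'$ be the perfect closure of $k$. Example~\ref{ex:start} and Proposition~\ref{prop:E} show that $S$ and $X_0$ are birational over $k'$. If its degree is $4$, let $k'=k(S\times X_0)$. Over $k'$, blowing up a general rational point turns each of $S$ and $X_0$ into a conic bundle with $\rho=2$ and degree $3$. For the blow-up $\widetilde S$ of $S_{k'}$, we have $\cat K_{\widetilde S}\simeq\cat K_{S_{k'}}$ by \cite[App.~B]{AB}. Applying Proposition~\ref{prop:C} to $\widetilde S$, we find again that $S$ and $X_0$ are birational over $k'$.

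By Theorem~\ref{thm:ST}, they are isomorphic over $k'$. These surfaces have no nonzero vector fields, so the scheme $\mathrm{Isom}(S,X_0)$ is finite \'etale over $k$. Since $k$ is separably closed in $k'$, this scheme has a $k$-point. \qed

\medskip
This also proves Theorem~\ref{thm:main} when $\deg(S)\leq4$.

\section{Surfaces of degree at least 5}\label{sec:high}

In this range, we recover the components from their splitting fields.

\begin{lemma}\label{lem:split}
Let $(L,\kappa)$ and $(L',\kappa')$ be \'etale algebras with Brauer classes of trivial corestriction. Suppose that both are cubic with $2$-torsion classes, or that both are quadratic with $3$-torsion classes. If they are split by the same field extensions of $k$, then they have the same nontrivial factors up to $k$-isomorphism.
\end{lemma}

\begin{proof}
We may assume that both classes are nonzero. The variety $T=R_{L/k}\SB(\kappa)$ has a point exactly over the splitting fields of $\kappa$. So for each field $N\supset k$, the group $A_N=\ker(\Br(N)\to\Br(N(T)))$ is the same for the two pairs. By the Hochschild--Serre spectral sequence and Shapiro's lemma, it is generated by the corestrictions of $\kappa$ from the factors of $L\otimes N$. In particular, for a factor $l$ of $L$, the component of $\kappa$ over $l$ lies in $A_l$. If $N$ is linearly disjoint from every factor of $L$, then $A_N$ is the image of $A_k$.

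Suppose that $L$ is a field, so that $A_k=0$. Some factor $l'$ of $L'$ has $A_{l'}\neq0$, so $L\otimes l'$ is not a field. As $[L:k]\leq3$, the field $L$ embeds in $l'$, and $L'\cong L$. The relation $\cor\kappa=0$ shows that the nonzero elements of $A_L$ are the conjugates of $\kappa$ under $\mathrm{Aut}(L/k)$. One of them is $\kappa'$.

Suppose that neither algebra is a field, and that $L=l\times k$ with $l$ a quadratic field with involution $\iota$. Then $\kappa=(\gamma,\cor\gamma)$ with $\gamma\neq0$. If $l$ is not a factor of $L'$, all components of $\kappa'$ are multiples of $\cor\gamma$. The function field of $\SB(\cor\gamma)$ then splits $\kappa'$, and hence $\kappa$. This gives $\gamma=(\cor\gamma)_l=\gamma+\iota\gamma$, which is absurd. So $L'\cong L$ and $\kappa'=(\gamma',\cor\gamma')$. The equality $\langle\gamma,\iota\gamma\rangle=A_l=\langle\gamma',\iota\gamma'\rangle$ forces $\gamma'\in\{\gamma,\iota\gamma\}$.

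By symmetry, it remains to treat two split algebras. The nonzero entries of $(a,b,a+b)$, or of $(\alpha,-\alpha)$, are determined with their multiplicities by the group $A_k$ that they generate.
\end{proof}

Over perfect fields, the equivalence of (1) and (3) below is due to \cite{ESS}.

\begin{proposition}\label{prop:high}
For minimal surfaces $S$ and $S'$ of degree at least $5$, the following are equivalent:
\begin{enumerate}
\item $S$ and $S'$ are birational.
\item The Brauer classes in $\GK_S$ and in $\GK_{S'}$ have the same common splitting fields over $k$.
\item $\GK_S=\GK_{S'}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The splitting fields are the fields over which the surface is rational, so (1) implies (2).

Assume (2). A field $N$ splits the $p$-primary members of a list if and only if the fixed field of a Sylow pro-$p$-subgroup of $G_N$ splits the whole list. So Lemma~\ref{lem:split} applies separately to the pairs $(L,\kappa)$ and to the pairs $(M,\lambda)$, and gives (3).

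Assume (3). If the list is empty, both surfaces are rational. Otherwise it determines the row of Table~\ref{table}. The surfaces $\SB(\alpha)$ and $\SB(-\alpha)$ are birational by a quadratic transformation. In the second row, the list determines the surface. In the third row, we have $\langle a,b\rangle=\langle a',b'\rangle$. After reordering, $a=a'$ and $b'\equiv b$ modulo $a$, so the two products have the same generic fibre over $\SB(a)$.

In degree $6$, we use three facts from \cite[\S9]{AB}, the first two of which are due to Blunk. The surface is determined by $(L,\kappa)$ and $(M,\lambda)$. The field $M$ splits $\kappa$, and $L$ splits $\lambda$. The link centred at a general point $x$ of degree $2$ preserves $(L,\kappa)$ and replaces $M$ by $k(x)$, while in degree $3$ it preserves $(M,\lambda)$ and replaces $L$ by $k(x)$.

If $\kappa$ and $\lambda$ are both nonzero, then $S\cong S'$. Suppose that $\lambda=0$, and let $M'$ be the quadratic field attached to $S'$. It splits $\kappa$, so $S_{M'}$ is rational. The field $k$ is infinite, as $\kappa\neq0$. Hence $R_{M'/k}(S_{M'})$ has a dense set of $k$-points, and $S$ has a closed point in general position with residue field $M'$. The link at this point ends at $S'$. The case $\kappa=0$ is symmetric.
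\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $\deg(S)\geq5$]
Let $S'$ be a minimal model of $X$. Under either condition of the theorem, $X$ has type $A$ by Lemma~\ref{lem:root}. So $\deg(S')\geq5$, and the blow-up formula gives a decomposition of $\Db(X)$ into the members of $\GK_{S'}$ and zero-dimensional components. If $X$ is birational to $S$, then $\GK_{S'}=\GK_S$ by Proposition~\ref{prop:high}, and (2) holds.

Conversely, assume (2). For a field $N\supset k$ with separable closure $N^s$, consider the cokernel of
\[
K_0(X_N)\longrightarrow K_0(X_{N^s})^{G_N}.
\]
It is additive in semiorthogonal decompositions. A component $\Db(l,\alpha)$ contributes $\bigoplus_i\ZZ/\ind(\alpha_{N_i})$, where $l\otimes N=\prod_iN_i$. Computing with our two decompositions, we see that the cokernel vanishes if and only if $N$ splits $\GK_S$, and also if and only if $N$ splits $\GK_{S'}$. By Proposition~\ref{prop:high}, $S$ and $S'$ are birational.
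\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} A.~Auel and M.~Bernardara, \emph{Semiorthogonal decompositions and birational geometry of del Pezzo surfaces over arbitrary fields}, Proc. Lond. Math. Soc. \textbf{117} (2018), 1--64. Numbering refers to the preprint arXiv:1511.07576.

\bibitem{BD} M.~Bernardara and S.~Durighetto, \emph{A categorical invariant for geometrically rational surfaces with a conic bundle structure}, arXiv:1909.12647.

\bibitem{BFSZ} F.~Bernasconi, A.~Fanelli, J.~Schneider, and S.~Zimmermann, \emph{Explicit Sarkisov program for regular surfaces over arbitrary fields and applications}, preprint, 2024.

\bibitem{Br2} T.~Bridgeland, \emph{Fourier--Mukai transforms for elliptic surfaces}, J. Reine Angew. Math. \textbf{498} (1998), 115--133.

\bibitem{Br1} T.~Bridgeland, \emph{Equivalences of triangulated categories and Fourier--Mukai transforms}, Bull. London Math. Soc. \textbf{31} (1999), 25--34.

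\bibitem{Coombes} K.~Coombes, \emph{Every rational surface is separably split}, Comment. Math. Helv. \textbf{63} (1988), 305--311.

\bibitem{CB} W.~Crawley-Boevey, \emph{Matrix problems and Drozd's theorem}, Banach Center Publ. \textbf{26} (1990), 199--222.

\bibitem{Elagin} A.~Elagin, \emph{A categorical Torelli theorem for quartic del Pezzo surfaces}, arXiv:2603.26579.

\bibitem{ESS} A.~Elagin, J.~Schneider, and E.~Shinder, \emph{Atomic decompositions for derived categories of $G$-surfaces}, arXiv:2512.05064.

\bibitem{GLL} O.~Gabber, Q.~Liu, and D.~Lorenzini, \emph{The index of an algebraic variety}, Invent. Math. \textbf{192} (2013), 567--626.

\bibitem{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem{Isk} V.~A.~Iskovskikh, \emph{Minimal models of rational surfaces over arbitrary fields}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43} (1979), 19--43.

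\bibitem{Kac} V.~Kac, \emph{Infinite root systems, representations of graphs and invariant theory}, Invent. Math. \textbf{56} (1980), 57--92.

\bibitem{Krah} J.~Krah, \emph{A phantom on a rational surface}, Invent. Math. \textbf{235} (2024), 1009--1018.

\bibitem{Langer} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. \textbf{159} (2004), 251--276.

\bibitem{Lieblich} M.~Lieblich, \emph{Moduli of complexes on a proper morphism}, J. Algebraic Geom. \textbf{15} (2006), 175--206.

\bibitem{LZ} X.~Lin and S.~Zhang, \emph{Orlov's rationality conjecture for surfaces}, arXiv:2609.21807.

\bibitem{Mukai} S.~Mukai, \emph{On the moduli space of bundles on K3 surfaces, I}, in Vector bundles on algebraic varieties (Bombay, 1984), Oxford Univ. Press, 1987, 341--413.

\bibitem{Schofield} A.~Schofield, \emph{Birational classification of moduli spaces of vector bundles over $\PP^2$}, arXiv:math/9912005.

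\bibitem{SeT} P.~Seidel and R.~Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. \textbf{108} (2001), 37--108.

\bibitem{ST} C.~Shramov and A.~Trepalin, \emph{Birational geometry of del Pezzo surfaces of degree 4}, arXiv:2512.19660.

\bibitem{Vial} C.~Vial, \emph{Exceptional collections, and the N\'eron--Severi lattice for surfaces}, Adv. Math. \textbf{305} (2017), 895--934.

\bibitem{Vos} V.~E.~Voskresenski\u\i, \emph{Algebraic groups and their birational invariants}, Transl. Math. Monogr. 179, Amer. Math. Soc., 1998.

\bibitem{Walter} C.~Walter, \emph{Irreducibility of moduli spaces of vector bundles on birationally ruled surfaces}, in Algebraic geometry (Catania, 1993/Barcelona, 1994), Dekker, 1998, 201--211.

\end{thebibliography}

\end{document}
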